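\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{propA}{Proposition A}
\newtheorem*{remark*}{Remark}
\def\R{\mathbb R}\def\S{\mathbb S}
\def\T{\mathcal T}\def\J{\mathcal J}\def\D{\mathcal D}\def\A{\mathcal A}
\def\Y{\mathcal Y}\def\N{\mathcal N}\def\M{\mathcal M}\def\Rr{\mathcal R}
\def\tr{\operatorname{tr}}\def\la{\langle}\def\ra{\rangle}
\newcommand{\Sp}[1]{{\mathfrak S_{#1}}}

\begin{document}
\title[The trilinear Hilbert transform and odd kernels in $L^1$]{The trilinear Hilbert transform and homogeneous singular integrals with odd kernels in $L^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the trilinear Hilbert transform with any three distinct nonzero real slopes maps $L^{p_1}(\R)\times L^{p_2}(\R)\times L^{p_3}(\R)$ to $L^p(\R)$ for all H\"older exponents with $2<p_1,p_2,p_3\le\infty$ and $1\le p<2$. The same bounds follow for trilinear singular integrals with kernels $\Omega(\frac{y}{|y|})|y|^{-3}$, where $\Omega\in L^1(\S^2)$ is odd and is supported away from the degenerate directions.
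\end{abstract}
\maketitle

\section{Introduction}

Calder\'on and Zygmund \cite{CZ} gave two sufficient conditions for convolution with $pv\,\Omega(y/|y|)|y|^{-n}$ to be bounded on $L^p(\R^n)$, $1<p<\infty$. One is that $\Omega$ has mean zero and lies in $L\log L$. The other is that $\Omega$ is odd and integrable, in which case the operator is an average of Hilbert transforms.

This paper concerns the second condition for the multilinear operator
\[
T^m_\Omega(f_1,\dots,f_m)(x)=pv\int_{\R^{mn}}\frac{\Omega(y/|y|)}{|y|^{mn}}\prod_{i=1}^mf_i(x-y_i)\,dy .
\]
All exponents below obey $\frac1p=\sum_{i=1}^m\frac1{p_i}$. When $n=1$ and $\Omega$ is odd, polar coordinates give
\begin{equation}\label{e:rot}
T_\Omega^m=\frac12\int_{\S^{m-1}}\Omega(\theta)H_\theta\,d\theta,\qquad
H_\theta(f_1,\dots,f_m)(x)=pv\int_\R\prod_{i=1}^mf_i(x-\theta_it)\frac{dt}t .
\end{equation}
Since $\Omega$ may concentrate at a pair of antipodal points, an estimate in terms of $\|\Omega\|_{L^1}$ requires an estimate for the multilinear Hilbert transform $H_\theta$.

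Regular kernels were treated in \cite{CM,GT} and rough ones in \cite{GHH,GHHP}. Dosidis and Slav\'ikov\'a \cite{DS} found the optimal open range of exponents for $\Omega\in L^q$, for every $q>1$ and every $m$. Kernels in $L(\log L)^\alpha$ are considered in \cite{Ha}. For $m=2$, the boundedness of $H_\theta$ is the theorem of Lacey and Thiele \cite{LT1,LT2}. Its uniform versions, for which see \cite{UW}, were applied to $T^2_\Omega$ in \cite{DGHST,DX}.

For $m=3$, to our knowledge, no $L^p$ bound for $H_\theta$ has been available; see \cite{Va} for a recent statement of the problem. The operator commutes with certain quadratic modulations, which wave packet analysis does not detect. If the integral is restricted to $N$ dyadic scales, the trivial bound $O(N)$ was improved to $o(N)$ by Tao \cite{Ta} (see also \cite{ZK}) and to $O(N^{1-\varepsilon})$ by Durcik, Kova\v c and Thiele \cite{DKT}. A variant with curvature is studied in \cite{BBL}. Demeter \cite{De} showed that boundedness can fail when the $p_i$ are close to $1$. We prove the following.

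\begin{theorem}\label{t:1}
Let $\theta_1,\theta_2,\theta_3$ be distinct nonzero real numbers, and let $2<p_1,p_2,p_3\le\infty$ and $1\le p<2$. Then, for Schwartz functions $f_1,f_2,f_3$,
\[
\|H_\theta(f_1,f_2,f_3)\|_{L^p(\R)}\le C\prod_{i=1}^3\|f_i\|_{L^{p_i}(\R)} .
\]
The constant $C=C(\theta,p_1,p_2,p_3)$ is locally bounded in $\theta$.
\end{theorem}

In particular $H_\theta$ maps $L^4\times L^4\times L^4$ to $L^{4/3}$ and $L^3\times L^3\times L^3$ to $L^1$. By \eqref{e:rot} and Minkowski's inequality we obtain a result at $q=1$.

\begin{theorem}\label{t:2}
Let $E\subset\S^2$ be a compact set on which $\theta_1,\theta_2,\theta_3$ are distinct and nonzero, and let $\Omega\in L^1(\S^2)$ be odd and supported in $E$. For the exponents of Theorem \ref{t:1},
\[
\|T^3_\Omega(f_1,f_2,f_3)\|_{L^p(\R)}\le C(E,p_1,p_2,p_3)\|\Omega\|_{L^1(\S^2)}\prod_{i=1}^3\|f_i\|_{L^{p_i}(\R)} .
\]
\end{theorem}

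\begin{remark*}
We do not obtain uniformity as $\theta$ degenerates, which would remove the support condition in Theorem \ref{t:2}. We make no claim that the range of exponents is optimal, and we do not treat $m\ge4$.
\end{remark*}

The proof lifts each function to $\R^3$. If one of them is a product of three functions of two variables, the problem becomes one about the triangular Hilbert transform. We repeatedly split functions into a sum of such products and a remainder, which is more uniform at each step. Estimating the products one at a time gives a bound of order one at each step. The main task is to gain a power of the uniformity parameter. The gain comes from treating many products together as a matrix of large rank, on those scales where its rank does not drop.

The triangular Hilbert transform was recently bounded at the exponents $(3,3,3)$ by OpenAI \cite{OAI}, building on the telescoping arguments of Kova\v c \cite{Ko} and Durcik \cite{Du}. We need local Schatten class estimates, which we prove in Lemma \ref{l:tri} by adapting that method. The heat flow of a matrix energy attached to a vertex, the comparison of its mixed derivative with other energies, the narrowing of one Gaussian, and the sorting of a trace by its largest singular value all come from \cite{OAI}. Our decomposition is a multiscale form of the weak regularity lemma \cite{FK,Go2}; regularity lemmas were first applied to this problem in \cite{Ta}. The notion of flatness is taken from Gowers's work on progressions of length four \cite{Go1}, and the descent through sizes is modelled on \cite{LT1}.

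Section \ref{s:red} reduces Theorem \ref{t:1} to Propositions \ref{p:atom} and \ref{p:step}. The first is proved in Section \ref{s:atom}. The second is proved in Section \ref{s:step}, after two preparatory sections.

\section{Reductions}\label{s:red}

Put $\theta_4=0$. Constants, including those implicit in $\lesssim$, may depend on an upper bound for the $|\theta_i|$ and a lower bound for the $|\theta_i-\theta_j|$. When a large parameter $R$ or $T$ is present, $\lessapprox$ also allows a fixed power of its logarithm. We write $\la\cdot\ra_I$ for an average, $\M$ for the Hardy--Littlewood maximal operator and $\Sp p$ for the Schatten classes. We use two classical facts, the first being the Loomis--Whitney inequality \cite{LW}.

\begin{propA}
For nonnegative functions $h_i$ on $\R^2$,
\[
\int_{\R^3}\big(h_1(x_2,x_3)h_2(x_1,x_3)h_3(x_1,x_2)\big)^{1/2}dx\le\prod_{i=1}^3\|h_i\|_1^{1/2}.
\]
If $0\le h\le T$, the integral of $\M h$ over a fixed cube is $\lesssim\|h\|_1\log T+T^{-1}$.
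\end{propA}

\subsection*{A local estimate}
For $x\in\R^4$ let $t(x)=\sum x_j$, $\xi(x)=\sum\theta_jx_j$ and $L_i=\xi-\theta_it$. Thus $L_i$ depends on all the variables except $x_i$. Fix a power of two $\rho$ such that $|L_i(x)|\le\frac14$ when $|x|_\infty\le100\rho$. Fix $\varphi\in C_c^\infty(-\rho,\rho)$ such that $\Phi=\varphi*\varphi*\varphi*\varphi$ has $\Phi'''(0)\neq0$; a slightly translated even bump will do. For a dyadic interval $I$, let $\Sigma_I$ be the plane on which $t=0$ and $\xi$ is the center of $I$. For $a\in\Sigma_I$ set
\[
\tau_{a,I}(F)=|I|^{-4}\int_{\R^4}F(x)\prod_{j=1}^4\varphi'\Big(\frac{x_j-a_j}{|I|}\Big)dx,\qquad
\Lambda_I(f_1,\dots,f_4)=\tau_{a,I}\Big(\prod_{i=1}^4f_i\circ L_i\Big).
\]
The form $\Lambda_I$ is independent of $a$ and involves only the restrictions of the $f_i$ to $I$.

A \emph{tree} $\T$ is a finite set of dyadic intervals which has a largest element $I_\T$, its top, and contains every dyadic interval lying between two of its members. Its \emph{exits} are the maximal dyadic subintervals of $I_\T$ not in $\T$. A subtree is a subset which is a tree. The \emph{cost} of a partition of $\T$ into subtrees $\J$ is $\sum|I_\J|/|I_\T|$. Let $f^I$ denote $f1_I$ transplanted affinely to $[0,1)$, and put
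\[
\|f\|_\T=\max_{I\in\T}\|f^I\|_2,\qquad
[f_1,f_2,f_3,f_4]_\T=\sum_{I\in\T}\frac{|I|}{|I_\T|}\sum|\Lambda_I(f_{i_1},\dots,f_{i_4})|,
\]
where the inner sum is over all orderings of the four functions. On a given tree we define
\[
\N(f)=\sup[f,h_1,h_2,h_3]_\J,\qquad \N(f,g)=\sup[f,g,h_1,h_2]_\J,
\]
the suprema being over subtrees $\J$ and functions with $\|h_i\|_\J\le1$. Let $M_\T h(u)=\max_{u\in I\in\T}\|h^I\|_2$. Stopping whenever one of the norms $\|h_i^I\|_2$ has grown by a large constant factor gives a sparse family of tops. Hence
\begin{equation}\label{e:stop}
[f,h_1,h_2,h_3]_\T\lesssim\N(f)\Big\la\prod_iM_\T h_i\Big\ra_{I_\T},
\end{equation}
and likewise with one or two free functions. In particular, in an estimate valid on all subtrees, one factor $\|h\|_\T$ may be replaced by $\|h^{I_\T}\|_2$.

\begin{prop}\label{p:loc}
On every tree, $\N(f)\lesssim\|f\|_\infty$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:1}]
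Let $p_4=p'$. By Proposition \ref{p:loc} and \eqref{e:stop}, we have $\sum_I|I||\Lambda_I|\lesssim\prod_{i=1}^4\|f_i\|_{p_i}$ when one exponent is infinite and the others exceed $2$. The convex hull of these reciprocal exponents is $\{0\le1/p_i<\frac12,\ \sum1/p_i=1\}$, so interpolation gives the estimate in the whole range. Now sum $|I|\Lambda_I$ over $\epsilon\le|I|\le\epsilon'$ and average over translations and dilations of the grid. The result is a constant multiple of
\[
\iint\prod_{i=1}^4f_i(\xi-\theta_it)\,\frac{\Phi'''(t/\epsilon)-\Phi'''(t/\epsilon')}t\,d\xi\,dt .
\]
As $\epsilon\to0$ and $\epsilon'\to\infty$, the kernel tends to $-\Phi'''(0)\,pv\frac1t$ plus a multiple of the Dirac mass. H\"older's inequality handles the latter.
\end{proof}

\subsection*{Measures of uniformity}
A \emph{cylinder of size $R$}, $R\ge4$, is a function on $\mathbf Q=[-2,2]^3$ given in the form
\[
G(y)=c(y_2,y_3)\,\alpha(y_1,y_2)\beta(y_1,y_3)^*,
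\]
where $c$ is scalar, $\alpha,\beta$ are row vectors in $\mathbb C^d$, $d\le R$, and $|c|,|\alpha|,|\beta|\le R$. It is \emph{normalized} if the three factors have $L^2$ norm at most $1$. It is \emph{special} if $c$ is a function of $y_2+y_3$ and $\alpha\beta^*$ vanishes unless $|y_2|,|y_3|\le1$. We regard $\alpha(y_1)$ and $\beta(y_1)$ as operators from $\mathbb C^d$ to $L^2$, and let $r=r(G)$ be the largest number $r\le R$ such that all of them have norm at most $r^{-1/2}$. Put
\[
\pi G(u)=\iint G(u-y_2-y_3,y_2,y_3)\,dy_2\,dy_3 .
\]

Let $f$ be supported in $[0,1]$. For $c$ supported in $[0,1]^2$, let $K_{f,c}(y_1)$ be the operator with kernel $f(y_1+y_2+y_3)c(y_2,y_3)$. Define
\begin{align*}
\|f\|_{X_R}&=\sup\Big\{\Big(\int\|K_{f,c}(y_1)\|_{\Sp4}^4dy_1\Big)^{1/4}:\ \|c\|_2\le1,\ \|c\|_\infty\le R\Big\},\\
\|f\|_{Z_R}&=\sup\Big\{\Big|\int f\,\overline{\pi G}\Big|:\ G\text{ is a normalized cylinder of size }R\Big\},\\
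\|f\|_*&=\sup\Big|\iint\prod_{i=1}^4f_i(\xi-\theta_it)\,d\xi\,dt\Big| .
\end{align*}
In the last line one $f_i$ equals $f$, and each of the others has $L^2$ norm at most $1$ and is supported in an interval of length $1$. We call $f$ \emph{$(\kappa,R)$-flat} if
\[
\sup_{\zeta\in\R}\Big|\int f(u+v)\overline{f(u)}e^{i\zeta u}du\Big|\le\kappa
\]
for all $v$ outside a set of measure $1/R$. On a tree $\T$, a bound for one of these norms, or flatness, is understood to hold for every $f^I$, $I\in\T$. Test functions with larger bounded supports may be used at the expense of a constant, by cutting and translating. Expanding the smooth kernel of $\Lambda_I$ in a Fourier series gives
\begin{equation}\label{e:one}
\N(f)\lesssim\|f^I\|_*\lesssim\|f^I\|_2\qquad\text{on the tree }\{I\}.
\end{equation}

\begin{claim}\label{c:norms}
Let $\|f\|_2\le1$.

\textup{(a)} If $\|c\|_2\le1$, $|c|\le R$ and $j\ge1$, then $\|K_{f,c}(y_1)\|_{\Sp\infty}\le1+\|f\|_{Z_{R^{j+2}}}$ outside a set of measure $R^{-j}$. In particular $\|f\|_{X_R}\lesssim1+\|f\|_{Z_{R^6}}$.

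\textup{(b)} We have $\|f\|_*\lesssim\|f\|_{X_R}+\sum_HH^{-1/2}(1+\|f\|_{Z_{H^5}})$, where $H$ runs over $R,2R,4R,\dots$.
\end{claim}

\begin{proof}
(a) Suppose that the bound fails on a set $E$ of larger measure. The rows and columns of $K_{f,c}$ have $L^2$ norm at most $R$, so for $y_1\in E$ its leading unit singular vectors are bounded by $R$. Multiply them by $|E|^{-1/2}1_E(y_1)$. Together with $\bar c$ they form a cylinder contradicting the definition of the $Z$ norm. The last assertion follows from $\|K\|_{\Sp4}^2\le\|K\|_{\Sp\infty}\|K\|_{\Sp2}$.

(b) After changes of variables we must bound $\iint f(y_2+y_3)g(y_2+\nu y_3)u(y_2)v(y_3)$, where $\nu\ne0,1$ and all supports lie in a fixed interval. Choose $p,q$ with $p+q=1$ and $p+\nu q=0$. The kernels $f(y_1+y_2+y_3)g(y_2+\nu y_3)$ are translates of one another in the direction $(p,q)$. So the part of $g$ where $|g|\le R$ contributes $O(\|f\|_{X_R})$.

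Suppose that $H<|g|\le2H$ on the support of $g$, which then has measure $O(H^{-2})$. The parts of $u,v$ exceeding $H^2$ have $L^1$ norm $O(H^{-2})$ and contribute $O(H^{-1})$, so we discard them. The function $\omega(y_2,y_3)=\int|u(y_2+pz)v(y_3+qz)|^2dz$ depends only on $y_2+\nu y_3$. By the Cauchy--Schwarz inequality, the region $\omega<H$ contributes
\[
\lesssim\Big(\iint|u(y_2)v(y_3)|^21_{g\ne0,\ \omega<H}\Big)^{1/2}\lesssim H^{-1/2}.
\]
The rest of the integral equals $\int f\,\pi G$, where $G$ is the product of
\[
\frac{g1_{\omega\ge H}}\omega|u(y_2)v(y_3)|,\qquad u(y_2+py_1)|u(y_2)|,\qquad v(y_3+qy_1)|v(y_3)| .
\]
These factors are $O(H^4)$, and their $L^2$ norms are $O(H^{-1/2})$, $O(1)$ and $O(1)$.
\end{proof}

\subsection*{Dictionaries}
In Section \ref{s:stable} we attach to each normalized cylinder of size $R$ functions $W_0\ge W_1\ge\cdots$ on $[0,1)$ such that
\begin{equation}\label{e:W}
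\int W_0\lessapprox1,\qquad W_k\ge\pi\Big(1_{10\mathbf Q}\prod_{v=c,\alpha,\beta}(1+\M|v|^2)^{1/2}\Big).
\end{equation}
Until then only these properties are used. A \emph{dictionary} $\D$ is a set of normalized cylinders, each with a positive \emph{price} $P$. An \emph{atom} $\psi$ is a function $\pi G|_{[0,1)}$, $G\in\D$, transplanted to a dyadic interval $J$. It is \emph{available} at every dyadic $I\subset J$. For $\ell=2^{-k}|J|$, let $W^\psi_\ell$ be $PW_k$ transplanted to $J$. For a finite formal sum $S=\sum z_\psi\psi$ put
\[
W^S_\ell=\sum|z_\psi|W_\ell^\psi,\qquad w_S(I)=\la W^S_{|I|}\ra_I .
\]
Note that $w_S(I)$ is at least the mean of $w_S$ over the two children of $I$. On a tree $\T$ we use the following terms.
\begin{itemize}
\item A \emph{$\D$-sum} is a sum $S$ of atoms available at $I_\T$ with $w_S\lesssim1$ on $\T$. It is \emph{$\D$-structured} if also $\|S\|_\T\lesssim1$.
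\item A $\D$-sum is \emph{$B$-stable} if $\la W^S_{|I_\T|}-W^S_{|I|}\ra_I\lesssim1/B$ for all $I\in\T$.
\item A function $U$ is \emph{$\D$-uniform} if $\|U\|_\T\lesssim1$ and $|\la U\bar\psi\ra_I|\lesssim w_\psi(I)$ for all $I\in\T$ and all atoms available at $I$.
\end{itemize}
All these properties pass to subtrees. Let $\A(s,R)$ consist of all normalized cylinders of size $R$, with price $\max(sr^{-1/4},s^2)$. Let $\Y(\kappa,R)$ consist of the special ones, with price $\kappa$.

\begin{claim}\label{c:wit}
Let $s,\kappa\in[1/R,R]$. If $U$ is $\A(s,R^9)$-uniform, then $\|U\|_{X_R}\lessapprox s$. If $U$ is $\Y(\kappa,R^3)$-uniform, then it is $(\kappa',R)$-flat with $\kappa'\lessapprox\kappa$.
\end{claim}

\begin{proof}
We may assume that $I=[0,1)$, $\|U\|_2\le1$ and $R$ is large. Since $\int\|K_{U,c}\|_{\Sp2}^2\le1$, the singular values below $s^2$ contribute at most $s^4$ to $\int\|K_{U,c}\|_{\Sp4}^4$. Given $s^2\le\lambda\le R$, let $r$ be the integral in $y_1$ of the number of singular values in $[\lambda,2\lambda)$. It suffices to show that $\lambda^4r\lessapprox s^4$. As $\lambda^2r\le1$, we may assume that $(s/R)^4\le r\le s^{-4}$. Let $\alpha$ and $\beta$ list the corresponding left and right singular vectors, multiplied by $r^{-1/2}$. There are at most $(R/\lambda)^2$ of these, and $|\alpha|,|\beta|\le r^{-1/2}R/\lambda$. So $\bar c\alpha\beta^*$ is a normalized cylinder of size $R^9$, and testing against it gives $\lambda\lessapprox sr^{-1/4}$.

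For flatness put $U'=U1_{|U|\le R^3}$. Since $\|U-U'\|_1\le R^{-3}$, replacing $\bar U$ by $\overline{U'}$ changes the supremum by at most $1/R$ outside a set of measure $R^{-2}$. Suppose that the new supremum exceeds $\kappa'$, at a frequency $\zeta(v)$, on a set $E$ of measure at least $1/(2R)$. Test $U$ against
\[
U'(y_2+y_3)\,|E|^{-1}1_E(y_1)\,z(y_1)\,e^{-i\zeta(y_1)(y_2+y_3)}1_{[-1,1]}(y_2)1_{[0,1]}(y_3),
\]
with suitable $|z|=1$. This is a bounded multiple of a normalized special cylinder, so $\kappa'\lessapprox\kappa$.
\end{proof}

\begin{claim}\label{c:dec}
Let $B\ge2$. Suppose that we are given boundedly many pairs $(h,\D)$ with $\|h\|_\T\le1$, and possibly a sum $g_0$ from some dictionary. Then $\T$ has a partition of cost $O(B)$ into single intervals and subtrees $\J$, called blocks, as follows. On each block $g_0$ is $B$-stable, and for each pair
\[
h=S+U+e,
\]
where $S$ is $\D$-structured and $B$-stable, $U$ is $\D$-uniform with constants $1$, and $\|e\|_\J\lesssim B^{-1/2}$. Moreover, for any two of the pairs and any functions $f,g$,
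\begin{equation}\label{e:RM}
\sum_\J\frac{|I_\J|}{|I_\T|}[f,g,h-S,h'-S']_\J\lesssim\N(f,g)\log^3B .
\end{equation}
The constants do not depend on the dictionaries.
\end{claim}

\begin{proof}
For each pair let $\Psi(I)$ be the infimum of $\frac12\|(h-S)^I\|_2^2+w_S(I)$ over sums of atoms available at $I$. By uniform convexity, $h-S$ converges in $L^2(I)$ along minimizing sequences to a function $U_I$, and every $S$ satisfies
\begin{equation}\label{e:conv}
\tfrac12\|(h-S)^I\|_2^2+w_S(I)\ge\Psi(I)+\tfrac12\|(h-S-U_I)^I\|_2^2 .
\end{equation}
Comparison with $S=0$ gives $\|U_I\|_{L^2(I)}\le\|h\|_{L^2(I)}$. Adding a small multiple of an atom gives $|\la U_I\bar\psi\ra_I|\le w_\psi(I)$.

Add up the functions $\Psi$ and $w_{g_0}$, and let $d(I)\ge0$ be the value of the total at $I$ minus its mean over the children. Then $\sum_{I\in\T}|I|d(I)\lesssim|I_\T|$. The single intervals of the partition are those at which the integer part of $B\sum_{I\subset I'\in\T}d(I')$ increases. They and the remaining subtrees have cost $O(B)$. In each remaining subtree the sum of $d$ along any chain is at most $1/B$.

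On such a subtree, with top $J$, choose $S$ almost optimal at $J$. On each exit $E$ let $U=U_E$ and $V=W^S_{|J|}-W^S_{|E|}$. Averaging over the exits shows that $U$ is uniform. Applying \eqref{e:conv} at the exits gives $\la|e|^2+V\ra_J\lesssim1/B$, and the function $V$ formed from $g_0$ obeys the same bound. Remove the maximal intervals on which one of the functions $|S|^2+W^S_{|J|}+B(|e|^2+V)$, or $BV$ for $g_0$, has average above a large constant, together with their descendants. What remains is a block. The removed intervals cover at most half of $J$, and we repeat the construction inside them. This at most doubles the cost. The same argument shows that the cost below any interval of $\T$ is $O(B)$.

We prove \eqref{e:RM} by the Rademacher--Menshov argument. Up to an arbitrarily small error, $h-S=U_{I_\J}$. Number the generations of the partition from the top. Let $U^m$ equal $U_I$ on each top $I$ of generation $m$, and on each exit $I$ of $\T$ not covered by these. By \eqref{e:conv}, $\sum_i\la|U^{m_{i+1}}-U^{m_i}|^2\ra_{I_\T}\lesssim1$ for every increasing sequence $(m_i)$. Discard the generations beyond $B^2$. Discard also the intervals on which some $|U^m|^2$ or $|U'^m|^2$, $m\le B^2$, has average above $B^4$, with their descendants. These cover a proportion $O(1/B)$ of $I_\T$, so they contribute $O(\N(f,g))$. Write $U^m$ as $U^0$ plus increments over dyadic intervals of indices, at most one of each length. Fix one length for $U$ and one for $U'$, and let $H,H'$ be the sums of all increments of these lengths with independent random signs. The corresponding contribution is at most
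\[
\mathbb E[f,g,H,H']\lesssim\N(f,g)\,\mathbb E\la M H\cdot MH'\ra_{I_\T}\lesssim\N(f,g)\log B,
\]
where the bracket and $M$ refer to the retained tree, on which $MH,MH'\le B^C$.
\end{proof}

\begin{claim}\label{c:pass}
There is a constant $C_0$ such that, for every dictionary $\D$ and every tree,
\[
\N(f)\le C_0\big(\|f\|_*+\sup\N(f,S)+\sup\N(U)\big).
\]
Here $S$ is $\D$-structured on some subtree, $U$ is $\D$-uniform with constants $1$ on some subtree, and $\N$ is computed on that subtree.
\end{claim}

\begin{proof}
Apply Claim \ref{c:dec} to the three other functions, and use \eqref{e:one} on the single intervals. The only term without an $S$ or a $U$ contributes $O(B\cdot B^{-3/2}\N(f))$. Since $\N(f)<\infty$, it is absorbed when $B$ is a large constant.
\end{proof}

\subsection*{The iteration}
We now state the two estimates on which the proof rests.

\begin{prop}\label{p:atom}
Let $\psi$ be an atom of size $R$ and price $P$, available at $I_\T$, and let $\|f\|_\T,\|g\|_\T,\|h\|_\T\le1$. Then $[\psi,f,g,h]_\T\lessapprox K\,w_\psi(I_\T)/P$, where $K$ is any one of
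\begin{enumerate}
\item[(a)] $1+\|f\|_{Z_{R^C}}$;
\item[(b)] $\|f\|_*+R^{-1}$, if the cylinder is special;
\item[(c)] $(\|f\|_{X_{R^C}}+R^{-1})(\|g\|_{X_{R^C}}+R^{-1})$.
\end{enumerate}
\end{prop}

\begin{prop}\label{p:step}
Let $\delta=1/20000$. There is a constant $D$ with the following property. Let $0<\sigma<\frac12$, $\sigma\le s\le\sigma^{-1}$, $\sigma^{-20}\le R\le\sigma^{-A}$ and $T=R^D$. Suppose that on a tree $\T$
\begin{equation}\label{e:hyp}
\|f\|_\T\le1,\quad\|f\|_*\le\sigma^{1/3},\quad\|f\|_{Z_T}\le\sigma^{-1},\quad\|f\|_{X_T}\le s,\quad f\text{ is }(\sigma^{1/5},T)\text{-flat}.
\end{equation}
Let $g=g_0+g_1$, where $\|g\|_\T\lesssim1$ and $g_0$ is an $\A(s\sigma^\delta,R)$-sum. Then for every $\varepsilon>0$
\[
\N(f,g)\lesssim_{A,\varepsilon}\sigma^{-\varepsilon}\big(\N(f,g_1)+\sigma^{2\delta}+\sigma^{2\delta}\N(f)\big).
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{p:loc}]
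Each use of Proposition \ref{p:step} improves $s$ but reduces $T$. We therefore restore $T$ periodically by means of the $Z$ norms.

Choose $m$ with $\frac\delta2(1+\frac\delta2)^{m-1}\ge2$. Starting from a small constant $\sigma_0$, define
\[
(\sigma_{n+1},s_n)=(\sigma_n^{\delta/2},\sigma_n^{-\delta/4})\ \text{ if }m\mid n,\qquad(\sigma_{n+1},s_n)=(\sigma_n^{1+\delta/2},\sigma_n)\ \text{ otherwise}.
\]
Then $\sigma_{n+m}\le\sigma_n^2$, and we can fix $0<\eta<\delta$, independent of $\sigma_0$, such that $\prod_{j<n}\sigma_j^{-\eta}\le\sigma_n^{-\delta/16}$. Let $R_n=\sigma_n^{-A_n}$ and $T_n=R_n^D$, where $A_n\ge20$ is $m$-periodic and is chosen so that $T_{n+1}^9\le R_n$ unless $m\mid n+1$. With a large constant $C$, put
\[
\tau_0(R)=C\log^CR,\qquad\tau_{n+1}(R)=C\sigma_n^{-\eta}(\log R)^C\tau_n(R^C).
\]
Since $n\lesssim\log\log(1/\sigma_n)$, for any prescribed $\varepsilon_0>0$ we have $\tau_n(R)\le\sigma_n^{-\delta/8}R^{\varepsilon_0}$ for all $n$ and $R$, provided $\sigma_0$ is small.

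Say that $f$ is of class $n$ on $\T$ if $\|f\|_\T\le1$, $f$ is $(\sigma_n^{1/5},T_n)$-flat, and
\[
\|f\|_{Z_R}\le\tau_n(R)\ \text{ for all }R,\qquad\|f\|_{X_{1/\sigma_n}}\le\sigma_n,\qquad\|f\|_{X_{T_n}}\le s_n .
\]
Take $\varepsilon_0$ small in terms of $D$ and the $A_n$. By Claim \ref{c:norms}, the last condition follows from the bound on the $Z$ norms when $m\mid n$, and every function of class $n$ satisfies \eqref{e:hyp} with parameters $\sigma_n,s_n,T_n$.

Fix $N$, and let $\N_n$ be the supremum of $\N(f)$ over functions of class $n$ on trees with at most $N$ scales. By \eqref{e:one}, $\N_n\lesssim N\sigma_n^{1/3}$. For $f$ of class $n$ apply Claim \ref{c:pass} with the union of three dictionaries. These are $\A(s_n\sigma_n^\delta,R_n)$, $\Y(\sigma_n^{1/4},T_{n+1}^3)$, and the normalized cylinders of all sizes $R$, priced at $\sigma_n^{-\eta}(\log R)^{C'}\tau_n(R^{C'})$ for a suitable constant $C'$. Increasing the $A_n$ if necessary, we see from Claim \ref{c:wit} and \eqref{e:W} that the uniform functions are of class $n+1$.

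Write a structured function as $g_0+g_1$, where $g_1$ contains the atoms from the last two dictionaries. Parts (a) and (b) of Proposition \ref{p:atom} give $\N(f,g_1)\lesssim\sigma_n^\eta$. Proposition \ref{p:step} with $\varepsilon=\eta/4$, followed by absorption of the term $\N(f)$, yields
\[
\N_n\le2C_0(\sigma_n^{\eta/2}+\N_{n+1})
\]
if $\sigma_0$ is small. As $\sigma_n$ decays doubly exponentially, iteration gives $\N_0\lesssim1$, uniformly in $N$.

Finally let $|f|\le1$. Then $\|f\|_{Z_R}\le1$ for all $R$, by Proposition A. Apply Claim \ref{c:pass} with $\A(\sigma_0^2,\sigma_0^{-20})$, $\Y(\sigma_0,T_0^3)$, and the normalized cylinders of all sizes $R$ priced at $\log^{C'}R$. The uniform functions are of class $0$. The structured ones contribute $O_{\sigma_0}(1)$, by Proposition \ref{p:atom}(a).
\end{proof}

\section{Proof of Proposition \ref{p:atom}}\label{s:atom}

We begin with triangular forms. Let $F_{12},F_{23},F_{31}$ be locally square integrable matrix-valued kernels, where $F_{ij}=F_{ij}(x_i,x_j)$. A dyadic square $Q$ with side $\ell$ and corner $(q_1,q_2)$ determines $q_3=-q_1-q_2$ and the intervals $J_i=q_i+[-10\ell,10\ell]$. We call $J_i\times J_j$ a window of $Q$, and write $\|F_{ij}\|_{Q,p}$ for $\ell^{-1}$ times the $\Sp p$ norm of the restriction of $F_{ij}$ to it. Put
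\[
\tau_Q=\sup\Big|\ell^{-3}\int_{\R^3}\tr(F_{12}F_{23}F_{31})\prod_{i=1}^3\phi_i'\Big(\frac{x_i-q_i}\ell\Big)dx\Big|,
\]
the supremum being over $\phi_i$ supported in $[-10,10]$ with $\|\phi_i\|_{C^{2N_0}}\le1$, where $N_0$ is a large constant.

Let $\Rr$ be a tree of dyadic squares. Two squares are neighbors if their sides differ by a factor at most $2$ and their distance is at most $100$ times the larger side. A square of $\Rr$ is a boundary square if it has a neighbor outside $\Rr$. Let $d_Q\ell$ be the distance from $Q$ to the boundary squares of the same size, and let $\omega_Q=(1+d_Q)^{-10}$. A boundary square of side $\ell$ lies within $O(\ell)$ of the perimeter of the top or of an exit of side $\gtrsim\ell$. The exits being disjoint, we get the Carleson condition
\begin{equation}\label{e:carl}
\sum_{Q\in\Rr,\ Q\subset P}\omega_Q|Q|\lesssim|P|\qquad\text{for all dyadic }P.
\end{equation}
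The same holds for trees of cubes in $\R^3$.

\begin{lemma}\label{l:tri}
Suppose that $\|F_{ij}\|_{Q,2}\le T$ for all $Q\in\Rr$. Then $\sum_\Rr|Q|\tau_Q\lessapprox\Xi:=\sum_\Rr\omega_Q|Q|\nu_Q$, where $\nu_Q$ is either of
\begin{enumerate}
\item[(i)] $1+\|F_{12}\|_{Q,4}^4+\|F_{23}\|_{Q,4}^4+\|F_{31}\|_{Q,2}^2$, with the kernels in any fixed order;
\item[(ii)] $1+T^41_{\|F_{12}\|_{Q,\infty}>1}+\|F_{23}\|_{Q,2}^2+\|F_{31}\|_{Q,2}^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each kernel, the union of the windows of all squares of $\Rr$ of side $\ell$ decreases with $\ell$. When working at a square of side $\ell$, we set the kernel equal to zero outside this union.

We first simplify case (ii). The set removed from the domain of $F_{12}$ in passing from $\ell$ to $\ell/2$ consists of dyadic squares of side $\ell/2$, each in the window of a boundary square. Let $O$ be the union of those on which the normalized operator norm exceeds $2$. Then $T^4|O|\lesssim\Xi$ and $\|F_{12}1_O\|_{Q,4}^4\lesssim T^4\la1_O\ra_{J_1\times J_2}^2$. By (i), \eqref{e:carl} and the Carleson embedding theorem, $F_{12}1_O$ contributes $\lessapprox\Xi$. The normalized operator norm on a square is at most the maximum of those on its children. So in case (ii) we may assume that $\|F_{12}\|_{Q,\infty}\lesssim1$ throughout $\Rr$.

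For powers of two $n\ge T^{-C}$ we assign a threshold $\lambda_{ij}(n)$ to each kernel. It is $n^{-1/2}$, $\min(n^{-1/4},Tn^{-1/2})$ or $CTn^{-1/2}$, according as the kernel is measured in $\Sp2$, $\Sp4$ or $\Sp\infty$.

\emph{Step 1: integration by parts.} Fix $0<u\le1$. In Steps 1--3, constants may contain a fixed power of $1/u$. Let $\mu_1,\mu_2,\mu_3$ be the Gaussian densities with means $a_1,a_2,a_3$ and variances $16s,us,16s$. Put
\[
A=\mu_1^{1/2}F_{12}\mu_2^{1/2},\qquad B=\mu_2^{1/2}F_{23}\mu_3^{1/2},\qquad\mathcal L=16\partial_1^2+u\partial_2^2+16\partial_3^2-2\partial_s,
\]
where $\partial_i=\partial/\partial a_i$. Take a smooth partition of unity $\chi_Q(a_1,a_2,s)$, indexed by all dyadic squares, with the natural derivative bounds. We require $\chi_Q$ to be supported where $\ell^2/8<s<2\ell^2$ and $(a_1,a_2)$ is within $20\ell$ of $Q$, and to be bounded below on $J_1\times J_2\times[\ell^2/4,\ell^2]$. Let $\vartheta=s^{-1/2}\vartheta_0((a_1+a_2+a_3)/\sqrt s)$, where $\vartheta_0\in C_c^\infty$ is even, nonincreasing on $\R_+$ and equal to $1$ on $[-60,60]$. Then $\mathcal L^*\vartheta=\partial_1\partial_3\tilde\vartheta$, where $\tilde\vartheta$ is formed in the same way from $(32+u)\vartheta_0(y)+\int_y^\infty v\vartheta_0(v)dv$. Note that $|\tilde\vartheta|\lesssim\vartheta$.

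Write $\{E\}=\sum_{Q\in\Rr}\int\chi_Q\vartheta E_Q\,da\,ds$ for a family of functions $E_Q$, and let $E_Q=0$ off $\Rr$. The functions $\mathcal L^*(\chi_Q\vartheta)-\partial_1\partial_3(\chi_Q\tilde\vartheta)$ have sum zero and $L^1$ norms $O(|Q|)$. Therefore
\begin{equation}\label{e:ibp}
\{\mathcal LE\}\lesssim\{|\partial_1\partial_3E|\}+\sum_{Q,Q'\text{ neighbors}}|Q|\sup|E_Q-E_{Q'}|,
\end{equation}
with the supremum over the support of $\chi_Q\chi_{Q'}\vartheta$.

\emph{Step 2: the first energy.} In this step divide each kernel by its threshold. Let $V=\binom{A}{B^*}$, so that $V^*V=A^*A+BB^*$, and let
\[
E=\tr V^*V-\log\det(1+V^*V).
\]
The operator $V^*V$ is linear in $(\mu_1,\mu_3)$, and $VV^*$, which gives the same energy, is linear in $\mu_2$. The heat equation thus gives
\[
\mathcal LE=16D_1+uD_2+16D_3,\qquad D_i=\|(1+H)^{-1/2}(\partial_iH)(1+H)^{-1/2}\|_{\Sp2}^2,
\]
where $H=V^*V$ for $i=1,3$ and $H=VV^*$ for $i=2$. Since $\partial_1\partial_3(V^*V)=0$, we also have $|\partial_1\partial_3E|\le(D_1D_3)^{1/2}$.

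The last sum in \eqref{e:ibp} is $\lessapprox n\Xi$. Indeed, if $d_Q\le\log T$, use the convexity of $x-\log(1+x)\le\min(x,x^2)$ to bound each energy by $n$ times a sum of the numbers $\nu_{Q''}$ with Gaussian weights. If $d_Q>\log T$, the cutoffs for $Q$ and $Q'$ agree within a distance comparable to $d_Q\ell$, and $|E_Q-E_{Q'}|\lesssim nT^Ce^{-d_Q^2/C}\lesssim n\omega_Q$.

If $A$ or $B$ is replaced by zero, the mixed derivative vanishes and \eqref{e:ibp} bounds all the $\{D_i\}$. Replacing $B$ by zero increases $(1+V^*V)^{-1}$, and so increases $D_1$. The same is true of $A$ and $D_3$. Hence $\{D_1+D_3\}\lessapprox n\Xi$, and a second use of \eqref{e:ibp} gives $\{D_2\}\lessapprox n\Xi$. The diagonal blocks of $1+VV^*$ are $1+AA^*$ and $1+B^*B$, so
\begin{equation}\label{e:en1}
\big\{\|(1+AA^*)^{-1/2}\partial_2(AB)(1+B^*B)^{-1/2}\|_{\Sp2}^2\big\}\le\{D_2\}\lessapprox n\Xi .
\end{equation}

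\emph{Step 3: the second energy.} In case (ii), with the original kernels, we claim that
\begin{equation}\label{e:en2}
\big\{\|\partial_2(AB)\|_{\Sp2}^2\big\}\lessapprox\Xi .
\end{equation}
Choose $z_0\approx u^{1/2}$ with $8z_0\|A\|^2\le1$ everywhere. For $0<z\le z_0$ put $P=(1-zA^*A)^{-1}$, $\tilde P=(1-zAA^*)^{-1}$ and
\[
E=\tr B^*PB=\|B\|_{\Sp2}^2+z\tr\big((AB)^*\tilde PAB\big).
\]
This energy is linear in $\mu_3$. Differentiate the first expression in $\mu_1$ and the second in $\mu_2$. With $X=\partial_1P$ and $Y(z)=\partial_2(AB)+z\,\partial_2(AA^*)\tilde PAB$, we find
\[
\mathcal LE=32\|P^{-1/2}XB\|_{\Sp2}^2+2uz\|\tilde P^{1/2}Y(z)\|_{\Sp2}^2,\qquad\partial_1\partial_3E=\tr XK,\quad K=\partial_3(BB^*).
\]
In an eigenbasis of $BB^*$, with eigenvalues $g_i$, and with $\eta=(u/T)^C$,
\[
|\tr XK|^2\le\big(2\|XB\|_{\Sp2}^2+\eta\|X\|_{\Sp2}^2\big)\,\mathcal F,\qquad\mathcal F=\sum_{i,j}\frac{|K_{ij}|^2}{g_i+g_j+\eta}.
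\]
Now $(g_i+g_j+\eta)^{-1}\lesssim\sum_nn(1+ng_i)^{-1}(1+ng_j)^{-1}$, summed over the admissible $n\le1/\eta$. So Step 2 for $B$ alone gives $\{\mathcal F\}\lessapprox\Xi$. Step 2 for $A$ alone gives $\{\|X\|_{\Sp2}^2+\|\partial_2(AA^*)\|_{\Sp2}^2\}\lesssim T^3\Xi$. The last sum in \eqref{e:ibp} is $\lessapprox\Xi$ as before, since $E\le2\|B\|_{\Sp2}^2$. Absorbing $\|XB\|_{\Sp2}^2$, we obtain $z\{\|Y(z)\|_{\Sp2}^2\}\lessapprox\Xi$.

View $yY(y^2)$ as a function with values in the Hilbert space with norm $\{\|\cdot\|_{\Sp2}^2\}^{1/2}$. Its norm is $\lessapprox\Xi^{1/2}$ for real $|y|\le\sqrt{z_0}$. On the disc $|y|\le2\sqrt{z_0}$ it is analytic and differs from $yY(0)$ by $O(T^C\Xi^{1/2})$. Hence its Taylor polynomial of degree $C\log T$ is $\lessapprox\Xi^{1/2}$ on the real interval. Bernstein's inequality at $y=0$ gives \eqref{e:en2}.

\emph{Step 4: passage to bumps.} Let $\mathbf A_{ij}$ be $F_{ij}$ weighted on both sides by square roots of Gaussians with means $q_i,q_j$ and variance $2\ell^2$. The integral defining $\tau_Q$ is $\tr(m_1\mathbf A_{12}m_2\mathbf A_{23}m_3\mathbf A_{31})$, where the $m_i$ are uniformly bounded multiplication operators. With $\mathbf A=\mathbf A_{12}/\lambda_{12}(n)$ and $\mathbf B=\mathbf A_{23}/\lambda_{23}(n)$, put
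\[
\Delta_2(n)=\sup_{\phi_2}\|(1+\mathbf A\mathbf A^*)^{-1/2}\mathbf Am_2\mathbf B(1+\mathbf B^*\mathbf B)^{-1/2}\|_{\Sp2}^2,\qquad\Delta_2'=\sup_{\phi_2}\|\mathbf A_{12}m_2\mathbf A_{23}\|_{\Sp2}^2 .
\]
If $\gamma_s$ is the centered Gaussian of variance $s$, Taylor's formula for $u\mapsto\gamma_{us}*\phi$ at $u=1$ reads
\[
\phi=\sum_{j<N_0}\frac{(-s/2)^j}{j!}\gamma_s*\phi^{(2j)}+\frac{(-s/2)^{N_0}}{(N_0-1)!}\int_0^1u^{N_0-1}\gamma_{us}*\phi^{(2N_0)}du .
\]
This expresses the differentiated bump in $x_2$ as a superposition of the functions $\ell\,\partial_2\mu_2$, $a_2\in J_2$. For $a_i\in J_i$ and $\ell^2/4\le s\le\ell^2$, the Gaussians of variance $2\ell^2$ are $\lesssim\mu_1$, $\gtrsim u^{1/2}\mu_2$ and $\lesssim\mu_3$, respectively. The operator $\mu_1^{1/2}(1+AA^*)^{-1}\mu_1^{1/2}=(\mu_1^{-1}+F_{12}\mu_2F_{12}^*)^{-1}$ increases with $\mu_1$ and decreases with $\mu_2$, and similarly for $B$. So for $N_0$ large, \eqref{e:en1} and \eqref{e:en2} give
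\[
\sum_\Rr|Q|\Delta_2(n)\lessapprox n\Xi,\qquad\text{and in case (ii)}\quad\sum_\Rr|Q|\Delta_2'\lessapprox\Xi .
\]
The first bound holds at all three vertices, and the second also at the vertex $1$.

\emph{Step 5: the trace.} Replace each $\mathbf A_{ij}$ by its part with singular values at most $\lambda_{ij}(n)$. For the smallest $n$ nothing changes, and the trace tends to zero as $n\to\infty$. We telescope in $n$, changing one factor at a time. A typical term is $\tr(m_1A_1m_2A_2m_3A_3)$, where the $A_i$ are spectral parts of the three operators below their thresholds, and the nonzero singular values of $A_2$ are comparable to $\lambda_{23}(n)$. Writing $A_2=A_2A_2^{-1}A_2$, we bound this term by a constant times
\[
\lambda_{23}^{-1}\|A_1m_2A_2\|_{\Sp2}\|A_2m_3A_3\|_{\Sp2}\lesssim\lambda_{12}\lambda_{23}\lambda_{31}\big(\Delta_2(n)\Delta_3(n)\big)^{1/2}.
\]
In case (i), $\sum_nn\lambda_{12}\lambda_{23}\lambda_{31}\lesssim\log T$, and we are done. In case (ii) the same argument treats $n>T^2$. For $n\le T^2$ the operator $\mathbf A_{12}$ is never truncated. The term above is then $\lesssim(\Delta_2'\Delta_3(n)/n)^{1/2}$, and the term in which $\mathbf A_{31}$ changes is symmetric to it.
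\end{proof}

We now add the fourth variable. Let $\T$ have top $[0,1)$, and let $O_k$ be the union of its intervals of length $2^{-k}$. A \emph{box} is a cube in $\R^4$ of side $30\rho2^{-k}$ which $L_1,L_2,L_3$ map into $O_k$. For $i=1,2,3$, let $K_i$ be a matrix-valued function on $\R^4$ independent of $x_i$. For fixed $x_4$ it is a kernel in the two remaining variables, and we assume that this kernel is supported in a fixed bounded square. On a box, let $P_i$ be the corresponding face and $\|K_i\|_p$ the Schatten norm on $P_i$ divided by the side length.

\begin{lemma}\label{l:tet}
Let $(p_1,p_2,p_3)$ be a permutation of $(2,4,4)$ or $(2,2,\infty)$. Let $h_i$ be supported in a fixed bounded square, with $T^{-1}\le h_i\le T$ there. Suppose that on every box $\|K_i\|_2\le T$ for all $x_4$, and
\begin{equation}\label{e:box}
\big\la\|K_i\|_{p_i}^{p_i}\big\ra_{x_4}^{2/p_i}\lesssim\inf_{P_i}\M h_i .
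\end{equation}
When $p_i=\infty$, we ask only that $\|K_i\|_\infty^2\lesssim\inf_{P_i}\M h_i$ outside a set of $x_4$ of relative measure $O(T^{-8})$. Then, with the kernels multiplied in cyclic order,
\[
\sum_{I\in\T}|I|\int_{\Sigma_I}|\tau_{a,I}(\tr K_1K_2K_3)|\,da\lessapprox\prod_{i=1}^3\|h_i\|_1^{1/2}.
\]
\end{lemma}

\begin{proof}
We may assume that $p_1,p_2<\infty$. Use $(x_1,x_2,x_4)$ as coordinates on a large bounded part of the hyperplane $t=0$. Call a dyadic cube $Q$ of side $\ell=\rho2^{-k}$ admissible if the cube in $\R^4$ of side $30\ell$ centered at its corner is a box. For fixed $x_4$, translate $x_3$ by $x_4$, and let $\tau_Q(x_4)$ be the quantity of Lemma \ref{l:tri} for the $(x_1,x_2)$ face of $Q$. By the choice of $\rho$, our sum is $\lesssim\sum_Q\ell^2\int\tau_Q(x_4)dx_4$, taken over the admissible cubes and their $x_4$ sides.

Let $n_i(Q)^2$ be $\inf_Q\M h_i$, rounded up to a power of two. It increases as $Q$ shrinks and takes $O(\log T)$ values. Split the admissible cubes into maximal trees on which $n_1,n_2,n_3$ are constant. The slice of such a tree at a fixed $x_4$ is a tree of squares, whose weights $\omega$ are at most those of the cubes. Apply Lemma \ref{l:tri} to the kernels $K_i/(Cn_i)$, integrate in $x_4$, and use \eqref{e:box} and \eqref{e:carl}. A tree with top $Q_0$ contributes $\lessapprox n_1n_2n_3|Q_0|$.

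Fix $(n_1,n_2,n_3)$. A top is either a maximal cube with these values, or has a parent which is not admissible. In the second case $\xi(Q_0)$ lies within $O(\ell)$ of an endpoint of $[0,1)$ or of an exit of $\T$ of length $\gtrsim\ell$. Such cubes satisfy a Carleson condition. So the total volume of the tops is at most a constant times the volume of their union. Our sum is therefore $\lessapprox\int\prod(\M h_i)^{1/2}$, over a bounded set, and Proposition A concludes the proof.
\end{proof}

Let $G$ be a cylinder of size $R$, not necessarily normalized, and place $\pi G$ in the fourth slot; the other slots are no different. Identify $y_1,y_2,y_3$, in any order, with the variables $(\theta_j-\theta_4)x_j$, $j\le3$. Then $\Lambda_I(f_1,f_2,f_3,\pi G)$ is a constant times $\int_{\Sigma_I}\tau_{a,I}(\tr K_1K_2K_3)\,da$, where $K_i$ is $f_i\circ L_i$ times the factor of $G$ not involving $x_i$. We are free to choose which factor goes with which function.

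Suppose that $f$, with $\|f\|_\T\lesssim1$, is paired with the factor $v$. A box involves at most two intervals of $\T$, and after rescaling the kernel becomes a sum of boundedly many kernels $K_{f^I,v}$. Then \eqref{e:box} holds, with $T=R^C$, for each of the following choices.
\begin{enumerate}
\item[(T1)] $p=2$ and $h=|v|^2+R^{-2}$.
\item[(T2)] $p=4$ and $h=(\|f\|_{X_{R^C}}+R^{-1})^2(|v|^2+R^{-2})$.
\item[(T3)] $p=\infty$, $v=c$ and $h=(1+\|f\|_{Z_{R^C}})^2(|c|^2+1)$. If $c$ is a function of $y_2+y_3$, the first factor may be replaced by $(\|f\|_*+R^{-1})^2$, with $h$ taken on an enlarged square.
\item[(T4)] $p=4$, $v=\alpha$ and $h=\kappa\gamma^{1/2}(|\alpha|^2/n+n)$, for any $1\le n\le2R$. Here $\kappa,\gamma\in[R^{-1},R^6]$, the function $f$ is $(\kappa,R^C)$-flat, and $\la\alpha^*\alpha(y_1,\cdot)\ra_J\le\gamma$ for all $y_1$ and all dyadic $J$ of the least length occurring in $\T$. The same holds for $\beta$.
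\end{enumerate}

Indeed, (T1) is Fubini's theorem. For scalar $v$, (T2) follows from the definition of $X_R$. For vector $v$, let $v_g$ be its inner product with a standard Gaussian vector. The Gram operator of the kernel on its scalar side is the expectation of those for $v_g$, so $\|K_{f,v}\|_{\Sp4}^2\le\mathbb E\|K_{f,v_g}\|_{\Sp4}^2$. The part $v'$ of $v_g$ exceeding $R^2$ is negligible, because $\int\|K_{f,v'}\|_{\Sp2}^4\lesssim\|v'\|_4^4$. Next, (T3) follows from Claim \ref{c:norms}(a), or from the definition of $\|\cdot\|_*$. In (T2) and (T3), a first factor exceeding $R^4$ may be replaced by $R^4$.

For (T4), the Gram operator has the kernel
\[
\int\overline{f(y_1+y_2+z)}f(y_1+y_2'+z)\,\Gamma(y_1;y_2,y_2')\,dy_1,\qquad\Gamma=\alpha(y_1,y_2')\alpha(y_1,y_2)^*,
\]
where $z$ is the rescaled $x_4$. This is a convolution in $z$. By Plancherel's theorem its $L^2(dz)$ norm is at most $\kappa\|\Gamma\|_{L^2(dy_1)}$, unless $y_2'-y_2$ is exceptional for flatness, in which case it is $O(R^2)$. Also $\|\Gamma\|_2^2=\int\|\alpha(y_1)\|_{\Sp4}^4\lesssim\gamma\la|\alpha|^2\ra_P$. So the left side of \eqref{e:box} is $\lesssim\kappa\gamma^{1/2}(1+\la|\alpha|^2\ra_P)^{1/2}$, which suffices.

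\begin{proof}[Proof of Proposition \ref{p:atom}]
Rescale so that $\psi=\pi G$ and $I_\T\subset[0,1)$. Cut $G$ along the dyadic cubes $Q$ of side $|I_\T|$ on which $y_1+y_2+y_3$ takes a value in $I_\T$. Each plane $y_1+y_2+y_3=u$, $u\in I_\T$, meets $9Q$ in a set of area $\gtrsim|I_\T|^2$. Hence, for $H\ge0$ and every interval $I\subset I_\T$,
\begin{equation}\label{e:avg}
\sum_Q|I_\T|^2\inf_{9Q}H\lesssim\la\pi(1_{10\mathbf Q}H)\ra_I .
\end{equation}
When $I_\T$ is rescaled to $[0,1)$, the piece on $Q$ becomes $|I_\T|^2$ times the projection of a cylinder on a unit cube. Each of its factors satisfies $\la|v|^2\ra_{3Q}\lesssim\inf_{9Q}\M|v|^2$. Apply Lemma \ref{l:tet} to each piece, with (T3), (T1), (T1) for parts (a) and (b), and with (T1), (T2), (T2) for part (c). Then sum, using \eqref{e:avg} and \eqref{e:W}.
\end{proof}

\section{Stable sums}\label{s:stable}

We now define the functions $W_k$. They record the scales at which a cylinder loses rank.

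Let $G=c\alpha\beta^*$ be normalized and of size $R$, and let $\gamma$ range over the powers of two in $[R^{-1},R^6]$. For $y_2$ in a dyadic interval $J$ of length $2^{-k}$, put
\[
\alpha_k^\gamma=\alpha\min\big(1,(\gamma/H)^{1/2}\big),\qquad H=\la\alpha^*\alpha(y_1,\cdot)\ra_J .
\]
Thus we truncate the singular values of $\alpha(y_1)$ on $J$ at $\sqrt\gamma$. We have $|\alpha_k^\gamma|\le|\alpha|$. On $J$, the operator $\alpha_k^\gamma(y_1)$ is $\alpha(y_1)$ followed by a contraction of $L^2(J)$, and $\alpha-\alpha_k^\gamma$ has rank at most $\tr H/\gamma$. Moreover $\alpha_k^\gamma$ is the point nearest to $\alpha$ in the convex subset of $L^2$ defined by $H\le\gamma$ for all $y_1$ and $J$. These sets decrease with $k$, so
\begin{equation}\label{e:pyth}
\|\alpha_k^\gamma-\alpha_{k'}^\gamma\|_2^2\le\|\alpha-\alpha_{k'}^\gamma\|_2^2-\|\alpha-\alpha_k^\gamma\|_2^2,\qquad k\le k'.
\end{equation}
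Define $\beta_k^\gamma$ in the same way.

Let $k_0=0$, and let $k_1<k_2<\cdots$ be the $O(R^{21})$ values of $k$ at which the integer part of $R^{20}\sum_\gamma(\|\alpha-\alpha_k^\gamma\|_2^2+\|\beta-\beta_k^\gamma\|_2^2)$ increases. An \emph{increment} is a function $\Delta\alpha=\alpha_{k_i}^\gamma-\alpha_{k_j}^\gamma$, where $[i,j)$ is a dyadic interval; it \emph{ends} at $k_j$. Summing over all $\gamma$ and all increments which end after $k$, put
\[
A_k=\sum\M|\Delta\alpha|^2,\qquad B_k=\sum\M|\Delta\beta|^2,\qquad E_k=r\sum\M|\Delta\alpha\,\beta^*|^2 .
\]
Let $\mathbf a=1+\M|\alpha|^2+A_0$, $\mathbf b=1+\M|\beta|^2+B_0$, $\mathbf c=1+\M|c|^2$ and $\mathbf e=1+r\M|\alpha\beta^*|^2+E_0$. We define
\[
W_k=\pi(1_{10\mathbf Q}\mathbf W_k),\qquad\mathbf W_k=\sqrt{\mathbf{abc}}\Big(1+\frac{A_k}{\mathbf a}+\frac{B_k}{\mathbf b}\Big)+\sqrt{\mathbf{ce}}\Big(1+\frac{E_k}{\mathbf e}\Big).
\]
By \eqref{e:pyth}, the bound $r\|v\beta^*\|_2^2\le\|v\|_2^2$ and Proposition A, each of $\mathbf a,\mathbf b,\mathbf c,\mathbf e$ has integral $\lessapprox1$ over $10\mathbf Q$. The Loomis--Whitney and Cauchy--Schwarz inequalities now give \eqref{e:W}.

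For stable sums, Proposition \ref{p:atom}(c) improves by a factor $1/B$.

\begin{prop}\label{p:stable}
Let $S$ be a $B$-stable $\A(s,R)$-sum on $\T$, where $B^4\le R$. Let $f,g,h$ have norm $O(1)$ on $\T$. Suppose that $f,g$ are $(\kappa,R^C)$-flat and have $X_{R^C}$ norms at most $s',s''$, where $\kappa,s',s''\in[1/R,R]$. For $1\le\Theta\le B$ there is a function $e$ with $\|e^{I_\T}\|_2\lessapprox\Theta B^{-1/2}$ such that
\[
[S-e,f,g,h]_\T\lessapprox\frac{s's''}{s^2}\,\frac1{\Theta B}+\kappa^{1/2}B\,\frac{s'+s''}s .
\]
If $\Theta=1$, then $e=0$.
\end{prop}

\begin{proof}
Fix a shortest interval $I\in\T$. Consider one atom, with price $P$, rescaled and cut into cubes $Q$ as in the proof of Proposition \ref{p:atom}. Let $|I_\T|=2^{-k}$ and $|I|=2^{-k'}$, and put $w=\la W_k\ra_I$ and $w'=\la W_k-W_{k'}\ra_I$. By stability, the sums of $Pw$ and of $Pw'$ over the atoms, weighted by the moduli of their coefficients, are $O(1)$ and $O(1/B)$.

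Write $\|\cdot\|_Q$ for the normalized $L^2$ norm on $Q$, and let $n_\alpha=1+\|\alpha\|_Q$. Choose $\gamma\approx B^4n_\alpha^2/r$, and put $\alpha^0=\alpha_k^\gamma$, $\alpha^1=\alpha_{k'}^\gamma$ and $\dot\alpha=\alpha^0-\alpha^1$. Do the same for $\beta$. On $Q$,
\begin{equation}\label{e:four}
\alpha\beta^*=(\alpha\beta^*-\alpha^0\beta^{0*})+\alpha^1\beta^{0*}+\dot\alpha\beta^{1*}+\dot\alpha\dot\beta^* .
\end{equation}
We apply Lemma \ref{l:tet} to each term, pairing $c$ with $h$ by (T1), and sum over $Q$ by \eqref{e:avg}.

For the second term use (T4) for $\alpha^1$, with $n=n_\alpha$, and (T2) for $\beta^0$. The third term is symmetric. Together they contribute
\[
\lessapprox\kappa^{1/2}Br^{-1/4}(s'+s'')w\le\kappa^{1/2}B\,\frac{s'+s''}s\,Pw .
\]

The first term is a kernel in $(y_2,y_3)$ whose rank has mean $O(r/B^4)$ in $y_1$, and whose norm on $Q$ is at most $2\|\alpha\beta^*\|_Q$. So its mean trace norm is $\lesssim B^{-2}r^{1/2}\|\alpha\beta^*\|_Q$. Write it as $ab^*$, with $a,b$ of dimension at most $2R$ and bounded by $2R$. For each $y_1$ put $H_a=\la a^*a\ra+R^{-10}$ and $H_b=\la b^*b\ra+R^{-10}$, and let $K=H_a^{1/2}H_b^{1/2}=V|K|$ be a polar decomposition. Then $aH_a^{-1/2}V|K|^{1/2}$ and $bH_b^{-1/2}|K|^{1/2}$ factor the same kernel. They are bounded by $R^C$, and their squared $L^2$ norms are at most $\|K\|_{\Sp1}\le\|ab^*\|_{\Sp1}+O(1/R)$. By (T2), this term contributes $\lessapprox s's''B^{-2}w\le s's''s^{-2}B^{-2}Pw$.

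We turn to the last term. The function $\dot\alpha$ is a sum of $O(\log R)$ increments ending in $(k,k']$, plus an error of $L^2$ norm $O(R^{-10})$. Each square in the $(y_1,y_2)$ plane is a face of only $O(1)$ of the cubes $Q$, so these errors contribute $O(w/R)$ to the sums below. The same applies to $\dot\beta$. We have the pointwise inequalities
\[
\sqrt{\mathbf c(A_k-A_{k'})(B_k-B_{k'})}\le\mathbf W_k-\mathbf W_{k'},\qquad\mathbf c(E_k-E_{k'})\le\mathbf W_k(\mathbf W_k-\mathbf W_{k'}).
\]
The first, with (T2), shows that the last term contributes
\begin{equation}\label{e:err1}
\lessapprox s's''(w'+w/R).
\end{equation}
Alternatively, let $e_\psi$ be the sum over $Q$ of $\pi(c\dot\alpha\dot\beta^*1_Q)$. Since $\dot\beta$ is $\beta$ followed by an operator of norm at most $2$, we have $\|\dot\alpha\dot\beta^*\|_Q\le2\|\dot\alpha\beta^*\|_Q$. The Cauchy--Schwarz inequality and the second pointwise inequality give
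\begin{equation}\label{e:err2}
\|e_\psi^{I_\T}\|_2\lesssim\sum_Q|I_\T|^2\|c\|_Q\|\dot\alpha\beta^*\|_Q\lessapprox r^{-1/2}\big(B^{-1/2}w+B^{1/2}w'\big).
\end{equation}
If $P\ge\Theta s^2$ we use \eqref{e:err1}. Otherwise $r^{-1/2}\le P^2/s^2\le\Theta P$; we then include $e_\psi$ in $e$ and use \eqref{e:err2}. The second case does not occur when $\Theta=1$. Summing over the atoms completes the proof.
\end{proof}

\section{Two fixed functions}

In this section $\|f\|_\T\le1$, and $S$ is a sum on $\T$ from a dictionary with sizes at most $T$ and prices at least $1/T$. Let $\N_1$ be $T^{-1}$ plus the largest value of $\N(f,S)$ on a subtree with one element.

\begin{lemma}\label{l:freeze}
The tree $\T$ has a partition of cost $O(T^C)$ into subtrees on which $\N(f,S)\lesssim\N_1$.
\end{lemma}

\begin{proof}
It suffices to treat the ordering $\Lambda_I(h,h',f,S)$. We refine the tree three times, each time at cost $T^C$. By \eqref{e:avg}, on any subtree $S$ is a combination of functions $\pi G$, rescaled to its top, where $G$ has scalar factors bounded by $1$ and the coefficients have total size $T^C$.

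First apply Claim \ref{c:dec} to $f$, with $\A(T^{-C'},T^{9C'})$ and $B=T^{2C'}$, where $C'$ is large. By Claim \ref{c:wit} and Lemma \ref{l:tet}, with constant $h_i$, the pieces $U$ and $e$ contribute $O(1/T)$ on every subtree of a block. So we may assume that $f$ has the same form as $S$, and that the top is $[0,1)$. Multiplying the two representations, we find that $\Lambda_I(h,h',f,S)$ is a superposition, of total mass $M\le T^C$, of expressions
\[
\int_{\Sigma_I}\tau_{a,I}\big((h\circ L_1)c_{23}c_{24}\cdot(h'\circ L_2)c_{13}c_{14}\cdot v\big)\,da .
\]
Here $c_{ij}=c_{ij}(x_i,x_j)$ and $v=v(x_1,x_2)$ are bounded by $1$ and have bounded support. Let $\mathbb E$ denote the average over the superposition.

For the second refinement let $\eta=(MT)^{-10}$. Form $v_k$ by truncating at $\eta$ the normalized singular values of $v$ on each dyadic square of side $2^{-k}$. As in \eqref{e:pyth}, the scales split into $O(1/\eta)$ ranges $[k,k']$ with $\mathbb E\|v_k-v_{k'}\|_2^2\le\eta$. We cut the tree accordingly. On a square of side $2^{-k}$ we have $v-v_k=vKv$ for an operator $K$ of norm at most $1/\eta$. So $v-v_k$ is an inner product of a function of $x_1$ and a function of $x_2$, with values in a Hilbert space and norms at most $1/\eta$.

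The part $v_k$ is negligible. Indeed, it satisfies \eqref{e:box} with $p=4$ and $h_3=\eta+|v_k-v_{k'}|^2$, while the other two kernels satisfy it with $h_1=h_2=1$. On any subtree, cut $(x_1,x_2,x_3)$ into cubes of the size of the top. Each square in $(x_1,x_2)$ is a face of $O(1)$ relevant cubes, so Lemma \ref{l:tet} bounds the contribution of $v_k$ by $M\eta^{1/2}\log^CT\lesssim1/T$.

On each subtree, what remains has the form
\[
\Lambda_I'=|I|^{-2}\iint\Psi_I(u_1,u_2)\,\la a(u_1),b(u_2)\ra\,h(u_1)h'(u_2)\,du_1du_2,
\]
where $u_i=L_i(x)$ and $a,b$ are Hilbert space valued functions bounded by $M'=T^C$. To see this, note that for fixed $(x_3,x_4)$, $x_2$ is an affine function of $u_1$ and $x_1$ is an affine function of $u_2$. The kernel $\Psi_I$ is a rescaled copy of a fixed nonzero smooth function, and is supported inside $I\times I$. It has mean zero in each variable, because $L_i$ is independent of $x_i$ and $\int\varphi'=0$. It is bounded away from zero on some rectangle $I'\times I''$ of dyadic intervals of fixed size and position relative to $I$. Each $\Lambda'_I$ has norm $O(\N_1)$. Dividing by $\Psi_I$ and expanding in a Fourier series, we get
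\[
\|G_b(I'')^{1/2}G_a(I')^{1/2}\|\lesssim\N_1,\qquad\text{where }G_a(J)=\la aa^*\ra_J,\quad G_b(J)=\la bb^*\ra_J .
\]

The functions $G_a,G_b$ are martingales bounded by $M'^2$ in $\Sp2$. Let $\eta'=(M'T)^{-2}$. Take as one-element subtrees those $I$ for which $G_a(I')-G_a(I)$ or $G_b(I'')-G_b(I)$ has norm above $\eta'$. Group the other intervals into maximal subtrees on which $G_a,G_b$ stay within $\eta'$ of their values at the top. By orthogonality of martingale differences, the cost is $T^C$.

On such a subtree $\J$, let $H_a=G_a(I_\J)+\eta'$ and $H_b=G_b(I_\J)+\eta'$. Then $\|H_b^{1/2}H_a^{1/2}\|\lesssim\N_1$. If $\|h\|_\J\le1$, the function $\mathbf h=hH_a^{-1/2}a$ satisfies $|\la\phi\mathbf h\ra_I|\le\|\phi\|_\infty$ for all $\phi$ and all $I\in\J$. For an integer $n\ne0$ it follows that
\[
\sum_{I\in\J}|I|\,\big|\la e^{2\pi inu/|I|}\mathbf h\ra_I\big|^2\lesssim n^2|I_\J| .
\]
Indeed, the averages of $\mathbf h$ over the exits $E$ form a bounded function, to which the usual Bessel inequality applies. The rest contributes $O(|n|\sum_{E\subset I}|E|^2/|I|^2)$ to each average. The same holds for $b$ and $h'$. Expand $\Psi_I$ in a Fourier series on $I\times I$, in which neither frequency vanishes, and apply the Cauchy--Schwarz inequality. This gives $\sum_\J|I||\Lambda_I'|\lesssim\N_1|I_\J|$.
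\end{proof}

\begin{prop}\label{p:two}
For every dictionary $\D$ and every $\varepsilon>0$,
\[
\N(f,S)\lesssim_\varepsilon T^\varepsilon\big(\N_1+\sup[f,S,g,h]_\J\big),
\]
where $\J$ is a subtree, $\|h\|_\J\le1$, and $g$ is $\D$-structured or $\D$-uniform on $\J$.
\end{prop}

\begin{proof}
Let $K$ be the quantity in parentheses. Number the generations of the partition in Lemma \ref{l:freeze}. Those beyond $CT^C$ lie in intervals covering at most half of $I_\T$, inside which we start again. So we may assume that there are $O(T^C)$ generations. Let $t(n)$ be the largest value of $\N(f,S)$ on a subtree contained in $n$ consecutive generations, so that $t(1)\lesssim\N_1$. Let $B\ge2$ be an integer. On a subtree with $Bn$ generations, apply Claim \ref{c:dec} to the two free functions, and also cut after every $n$ generations. The common refinement has cost $O(B)$. The only term not bounded by $K$ contains both errors, so
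\[
t(Bn)\lesssim BK+B\cdot B^{-1}t(n).
\]
With $B\approx T^\varepsilon$, we need only $O(1/\varepsilon)$ iterations.
\end{proof}

\section{Proof of Proposition \ref{p:step}}\label{s:step}

In this section $\preceq$ allows a factor $C_{A,\varepsilon}\sigma^{-\varepsilon}$, for every $\varepsilon>0$. Put
\[
b=\sigma^{-4\delta},\qquad B=b^{100}=\sigma^{-1/50},\qquad n=1/(2\delta).
\]
Let $\epsilon_1=-1$ and $\epsilon_i=i$ for $2\le i\le n$. Put $s_i=sb^{\epsilon_i}$, so that $s_n\ge\sigma^{-1}$. Let $R_i=R^{C_1^i}$ and $D=C_1^{n+1}$, where $C_1$ is at least nine times the exponents in Propositions \ref{p:atom} and \ref{p:stable}. We use the decreasing family of dictionaries
\[
\D_j=\Y(\sigma^{1/5},T^3)\cup\bigcup_{i=j}^n\A(s_i,R_i),\qquad1\le j\le n .
\]
Below, $h$ denotes any function of norm $O(1)$ on the subtree under consideration.

\subsection*{Estimates with a uniform function}
By \eqref{e:hyp} and Proposition \ref{p:atom}(a),(b), every $\D_n$-sum $S$ satisfies
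\begin{equation}\label{e:top}
\N(f,S)\preceq\sigma^{1/3-1/5}+\sigma^{-1}s_n^{-2}\lesssim B^{-3}.
\end{equation}
Let $S$ be a $\D_j$-sum, and let $U$ be $\D_l$-uniform, where $l=j+1$ or $j<l\le50$. By Claim \ref{c:wit}, $U$ is $(\kappa,T)$-flat with $\kappa\preceq B^{-10}$. For $i<n$, its $X_{R_i^C}$ norm is $\preceq s_{\max(l,i+1)}$. Apply Proposition \ref{p:atom}(c), or Proposition \ref{p:stable} with $\Theta=1$, to the atoms of each $\A(s_i,R_i)$, $i<n$, and use \eqref{e:top} for the others. We obtain
\begin{align}
[f,S,U,h]&\preceq b^{l-2\epsilon_j}+B^{-3},\label{e:u1}\\
[f,S,U,h]&\preceq B^{-1}b^{l-2\epsilon_j}+B^{-3}\qquad\text{if $S$ is $B$-stable}.\label{e:u2}
\end{align}
Since $s\sigma^\delta=sb^{-1/4}$, the same argument shows, when $g_0$ is $B$-stable and $1\le l\le50$, that
\begin{equation}\label{e:u3}
[f,g_0,U,h]\preceq B^{-1}b^{\epsilon_l+1/2}.
\end{equation}

\subsection*{Two free functions}
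Let $\nu_j$ be the supremum of $\N(f,S)$ over $\D_j$-structured $S$ on subtrees. For $2\le j<n$, apply Proposition \ref{p:two} with $\D_{j+1}$. By \eqref{e:one} and \eqref{e:u1},
\[
\nu_j\preceq B^{-3}+b^{1-j}+\nu_{j+1}.
\]
With \eqref{e:top}, this gives $\nu_{50}\preceq b^{-49}$. Now apply Proposition \ref{p:two} with $\D_{50}$, and use \eqref{e:u2}. We find that
\begin{equation}\label{e:G2}
\N(f,S)\preceq b^{-48}\qquad\text{if $S$ is $\D_1$-structured and $B$-stable}.
\end{equation}
We argue in the same way for $g_0$, using \eqref{e:u3}. On single intervals, and against structured functions, we write $g_0=g-g_1$. So on any subtree where $g_0$ is $B$-stable,
\begin{equation}\label{e:G2'}
\N(f,g_0)\preceq b^{-48}+\N(f,g_1).
\end{equation}

\subsection*{The blocks}
It suffices to bound $[f,g,h_1,h_2]_\T$ when $\|h_i\|_\T\le1$. Apply Claim \ref{c:dec} to $g_0$ and to all pairs formed by one of $g,h_1,h_2$ and one of the $\D_j$. The single intervals contribute $O(B\sigma^{1/3})$. Fix a block. On it, each of the three functions has decompositions $S^j+U^j+e^j$, $1\le j\le n$.

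Call a function \emph{basic} if it is a linear combination of these pieces with bounded coefficients. For $i<j$ we have
\[
S^i=S^j+(U^j-U^i)+(e^j-e^i),\qquad U^j=(S^i-S^j)+U^i+(e^i-e^j).
\]
Hence, for every $j$, a basic function can be written as $S'+U+e$, where $S'$ is basic, $\D_j$-structured and $B$-stable, $U$ is $\D_j$-uniform, and $e$ has norm $O(B^{-1/2})$.

Let $S,F,F'$ be basic, with $S$ also $\D_j$-structured and $B$-stable. We claim that
\begin{align}
[f,S,F,h]&\preceq b^{-96},\label{e:G1}\\
[f,S,F,F']&\preceq B^{-1}b^{-1}\qquad\text{if }j\ge2.\label{e:G0}
\end{align}
Both are proved by downward induction on $j$, starting from \eqref{e:top}. Write $F=S'+U+e$ relative to $\D_{j+1}$. The term with $S'$ is covered by the induction hypothesis, with $S$ in the role of $F$. The term with $U$ is bounded by \eqref{e:u2}, which gives $B^{-1}b^4$ in general and $B^{-1}b^{-1}$ when $j\ge2$. In \eqref{e:G1}, the term with $e$ is $\preceq B^{-1/2}b^{-48}$ by \eqref{e:G2}. In \eqref{e:G0}, it is $\preceq B^{-1/2}b^{-96}$ by \eqref{e:G1}. This proves the claim.

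Denote the pieces of $h_i$ by $S_i^j,U_i^j,e_i^j$, and put $\tilde h_i=h_i-S_i^2=U_i^2+e_i^2$. By \eqref{e:G0},
\begin{equation}\label{e:split}
[f,g,h_1,h_2]\preceq B^{-1}b^{-1}+[f,g_1,\tilde h_1,\tilde h_2]+[f,g_0,\tilde h_1,\tilde h_2].
\end{equation}
By \eqref{e:RM}, the total contribution of the middle term over all blocks is $\preceq\N(f,g_1)$. We expand the last term. By \eqref{e:G2'}, the part with both errors is $\preceq B^{-1}(b^{-48}+\N(f,g_1))$. By \eqref{e:u3}, the parts with one error are $\preceq B^{-3/2}b^{5/2}$. In the remaining part write $U_i^2=U_i^1+V_i$. The terms containing some $U_i^1$ are $\preceq B^{-1}b^{-1/2}$, by \eqref{e:u3} with $l=1$.

We are left with $[f,g_0,V_1,V_2]$. Here $V_i$ is $\D_2$-uniform. Also $V_i=S_i'+e_i'$, where $S_i'=S_i^1-S_i^2$ is basic, $\D_1$-structured and $B$-stable, and $e_i'$ has norm $O(B^{-1/2})$. Proposition \ref{p:stable} with $\Theta=b^3$ provides a function $e$, of $L^2$ mean $\preceq b^3B^{-1/2}$ on the top of the block, such that
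\[
[f,g_0-e,V_1,V_2]\preceq b^{5/2}\,b^{-3}B^{-1}=B^{-1}b^{-1/2}.
\]
Finally, we treat $e$ as a free function, as permitted by the remark after \eqref{e:stop}. Using \eqref{e:G1} and \eqref{e:G2},
\begin{align*}
[f,e,V_1,V_2]&\le[f,e,S_1',V_2]+[f,e,e_1',S_2']+[f,e,e_1',e_2']\\
&\preceq b^3B^{-1/2}\big(b^{-96}+B^{-1/2}b^{-48}+B^{-1}\N(f)\big)\preceq B^{-1}b^{-1}\big(1+\N(f)\big).
\end{align*}
So the last term of \eqref{e:split} is $\preceq B^{-1}\big(\N(f,g_1)+b^{-1/2}+b^{-1/2}\N(f)\big)$. The partition has cost $O(B)$, and $b^{-1/2}=\sigma^{2\delta}$. Summing over the blocks proves Proposition \ref{p:step}, and with it Theorems \ref{t:1} and \ref{t:2}. \qed

\end{document}
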